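\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\Per{\operatorname{Per}}
\begin{document}
\title[Maximal Lyapunov exponents of polynomials]{Maximal Lyapunov exponents and the growth of spherical derivatives for polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For a polynomial $f$ and an open set $U$ meeting its Julia set, the exponential growth rate of $\sup_{z\in U}(f^n)^\#(z)$ is the supremum of the Lyapunov exponents of the cycles of~$f$. We show that, in every degree, this supremum is attained for almost every hyperbolic polynomial. It is attained by a single cycle, which carries the only invariant measure of maximal exponent and keeps this property under perturbation. This proves the Hunt--Ott conjecture for the Lyapunov exponent in these families. We also show that exceptional polynomials exist.
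\end{abstract}
\maketitle

\section{Introduction and results}\label{intro}
Let $f$ be a non-linear entire function with iterates $f^n$ and Julia set $J(f)$. The failure of normality on $J(f)$ can be measured by the spherical derivative $f^\#=|f'|/(1+|f|^2)$. By Marty's theorem, the sequence
\[
\mu(U,f^n)=\sup_{z\in U}(f^n)^\#(z)
\]
is unbounded whenever the open set $U$ meets $J(f)$. Bergweiler, Yao and Zheng~\cite{BYZ} asked for its rate of growth and estimated it from below by means of the iterated maximum modulus.

For a polynomial of degree $d$ their bound has order $d^n$, but the true growth is usually faster. If $z$ has period $q$ and multiplier $\lambda$, its Lyapunov exponent is $\chi(f,z)=(\log|\lambda|)/q$. A theorem of Przytycki (see~\cite[Section~1]{BYZ}) says that
\begin{equation}\label{prz}
\lim_{n\to\infty}\frac1n\log\mu(U,f^n)=\beta(f):=\sup_{z\in\Per(f)}\chi(f,z),
\end{equation}
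and Eremenko and Levin~\cite{EL} proved that $\beta(f)>\log d$ unless $f$ is conjugate to $z^d$. We study whether the supremum in~\eqref{prz} is attained, so that a single cycle is responsible for the growth.

We identify the monic centered polynomials of degree $d$ with $\C^{d-1}$. Let $\mathcal H_d$ be the open subset of \emph{hyperbolic} polynomials, for which every critical orbit tends to $\infty$ or to an attracting cycle. For $f\in\mathcal H_d$ the number $\beta(f)$ is the maximum of $\chi_\nu=\int\log|f'|\,d\nu$ over all invariant probability measures $\nu$ on $J(f)$. A measure attaining this maximum is called \emph{maximizing}.

\begin{theorem}\label{thm1}
For every $d\geq2$ there is an open set $\mathcal O_d\subset\mathcal H_d$ such that $\mathcal H_d\setminus\mathcal O_d$ has Lebesgue measure zero and every $f\in\mathcal O_d$ has exactly one maximizing measure. This measure is supported on a cycle, which depends holomorphically on~$f$.
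\end{theorem}

Hunt and Ott~\cite{HO} conjectured that, in typical families of chaotic systems, optimal orbits are periodic for almost every parameter. Bousch~\cite{Bousch} confirmed this for the doubling map and the functions $\cos2\pi(x-\tau)$. Periodicity is also known to be typical when the function to be maximized ranges over an infinite-dimensional space. See Contreras~\cite{Contreras} and Hao, Koval and Li~\cite{HKL} for Lipschitz functions, and Gao, Shen and Zhang~\cite{GSZ} for smooth and analytic functions on the circle. The perturbations used there are not available for $\log|f'|$, which depends on only $d-1$ parameters.

The closest earlier result is due to Bianchi, Huang, Li and Sun~\cite{BHLS}. Extending work of Gao and Shen~\cite{GS}, they showed that the maximizing measures of a hyperbolic rational map not conjugate to $z^{\pm d}$ have zero entropy. Our proof starts from their theorem.

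Recall that a Poincar\'e function of a repelling point $z$ of period $q$ and multiplier $\lambda$ is an entire solution of $\Phi(\lambda w)=f^q(\Phi(w))$ with $\Phi(0)=z$ and $\Phi'(0)\neq0$.

\begin{corollary}\label{cor}
Let $f\in\mathcal O_d$, and let $q$ and $\lambda$ be the period and multiplier of the cycle in Theorem~\ref{thm1}. For every open set $U$ meeting $J(f)$ there are $c,C>0$ such that
\[
c|\lambda|^{n/q}\leq\mu(U,f^n)\leq C|\lambda|^{n/q}\quad\text{for all }n.
\]
A Poincar\'e function of $f$ has bounded spherical derivative if and only if it belongs to a point of this cycle.
\end{corollary}

The exceptional set in Theorem~\ref{thm1} cannot be omitted in general.

\begin{theorem}\label{thm2}
There is a hyperbolic polynomial for which the supremum in~\eqref{prz} is not attained.
\end{theorem}

The example adapts the Sturmian mechanism of~\cite{Bousch}, which Bousch and Mairesse~\cite{BM} used to disprove the finiteness conjecture for matrix products. We do not settle whether Theorem~\ref{thm1} extends to non-hyperbolic polynomials or to rational functions.

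The idea behind Theorem~\ref{thm1} is as follows. Orbits of maximal exponent define a monotone relation between a complex coordinate for the past and one for the future. A closed chain in this relation gives a holomorphic function of the parameter. Its real part nearly vanishes by maximality. Its imaginary part is the flux of a monotone vector field through a polygon, and so cannot be small. For almost every parameter these two facts are incompatible. This forces the maximal orbits to have linear complexity, and their minimal sets to have finitely generated cohomology. We then carry a minimal set around loops in parameter space and find that its cohomology is not finitely generated, unless it is a cycle.

\section{Background from dynamics and function theory}\label{prelim}
We write $c,C$ for positive constants which may change from line to line, and $x\asymp y$ if $cx\leq y\leq Cx$. The first lemma is known as Ma\~n\'e's lemma; see~\cite[Lemma~4.1]{BHLS}. The second is~\cite[Theorem~1.1]{BHLS}.

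\begin{lemma}\label{mane}
For $f\in\mathcal H_d$ there is a Lipschitz function $u\colon J(f)\to\R$ such that
$\Delta:=\beta(f)+u\circ f-u-\log|f'|\geq0$.
\end{lemma}

\begin{lemma}\label{entropy}
If $f\in\mathcal H_d$ is not conjugate to $z^d$, then every maximizing measure has zero entropy.
\end{lemma}

A \emph{hyperbolic set} is a compact set $X$ with $f(X)\subset X$ on which some iterate is uniformly expanding. We freely use bounded distortion and shadowing for such sets, and the fact that they move holomorphically, by uniquely determined conjugacies, when $f$ is perturbed~\cite{PU}. We say that $X$ \emph{continues} along a path of polynomials if these local motions carry it along the whole path.

The \emph{shift locus} consists of those $f\in\mathcal H_d$ whose critical points all escape. There $f|_{J(f)}$ is conjugate to the one-sided shift on $d$ symbols. The next lemma combines results in~\cite{DP} and~\cite{BDK}.

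\begin{lemma}\label{shift}
The shift locus is connected. Every automorphism of the one-sided $d$-shift is obtained by continuing $J(f)$ along a loop in it.
\end{lemma}

The following is a case of the pinching theorem of Cui and Tan~\cite[Theorem~1.5]{CT}.

\begin{lemma}\label{pinch}
Let $f\in\mathcal H_d$ have an attracting cycle with non-zero multiplier, and let $q\geq2$. There is a path of polynomials $f_\tau=\eta_\tau\circ f\circ\eta_\tau^{-1}$, $0\leq\tau<\infty$, starting at $f$, where $\eta_\tau$ is quasiconformal, and conformal in the other attracting basins, with the following property. As $\tau\to\infty$, the multiplier tends to $e^{2\pi i/q}$, and $f_\tau$ and $\eta_\tau$ converge uniformly on the sphere.
\end{lemma}

Here one pinches a curve of rotation number $1/q$ in the quotient torus of the cycle. The hypothesis of~\cite{CT}, that the lifts of this curve do not separate $J(f)$, holds since $J(f)$ is the boundary of the basin of~$\infty$.

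For the next lemma see~\cite{Milnor}. Angles are measured in $\R/\Z$.

\begin{lemma}\label{rays}
Let $f(z)=z^2+c$, with $c$ on the parameter ray of angle $\tau\in(0,1)$. The dynamic ray of angle $\alpha$ is smooth unless $2^j\alpha=\tau$ for some $j\geq1$. A smooth ray lands at the point of $J(f)$ whose itinerary is that of $\alpha$ with respect to the two arcs bounded by $\tau/2$ and $(\tau+1)/2$.

Suppose that several periodic rays land at each point of a cycle, and let $I$ be the shortest arc bounded by two of their angles with a common landing point. Then the parameter rays at the endpoints of $I$ land at the same parabolic parameter.
\end{lemma}

For a subshift $K$, with shift $\sigma$, let $p(n)$ be the number of words of length $n$ occurring in~$K$. Its \emph{Rauzy graph} $G_n$ has these words as vertices and the words of length $n+1$ as directed edges. We need a theorem of Cassaigne~\cite{Cassaigne}.

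\begin{lemma}\label{cass}
If $K$ is minimal and $p(n)=O(n)$, then $p(n+1)-p(n)$ is bounded.
\end{lemma}

Following Lempel and Ziv~\cite{LZ}, let $\Lambda(x)$ be the least number of pieces into which the word $x$ can be cut so that each piece is a letter or has an occurrence starting earlier in~$x$. Clearly $\Lambda(xy)\leq\Lambda(x)+\Lambda(y)$. Put
\[
\kappa(N)=\log N\cdot\max\{\Lambda(x)\colon x\text{ occurs in }K,\ |x|\leq N\}.
\]

\begin{lemma}\label{lz}
If $K$ has zero entropy, then $\kappa(N)=o(N)$. If $p(n)=O(n^A)$ with $A\geq1$, then $\kappa(N)=O(N^{1-1/A}\log^2N)$.
\end{lemma}
\begin{proof}
Call a dyadic block of $x$ new if it has no earlier occurrence. Consider a new block of length $k$, other than the first and the last one. The $k$ subwords of length $2k$ starting $0,\dots,k-1$ places before it are first occurrences. Hence there are at most $2+\min\{p(2k),N\}/k$ new blocks of length~$k$. Cutting $x$ into new letters and maximal blocks which are not new, we get
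\[
\Lambda(x)\leq C\sum_{k=2^i\leq N}\bigl(1+\min\{p(2k),N\}/k\bigr).
\]
This gives the second claim. For the first, split the sum at $k=L\log N$ with $L$ arbitrarily large.
\end{proof}

Let $B(t,\rho)$ denote a ball in $\C^{d-1}$. For a holomorphic function $H$ and $M\geq2$ we consider the condition
\begin{equation}\label{doub}
\sup_{B(t,20\rho)}|H|\leq M\omega,\qquad\text{where }\omega=\sup_{B(t,\rho)}|H-H(t)|>0.
\end{equation}

\begin{lemma}\label{remez}
If~\eqref{doub} holds, the proportion of $B(t,\rho)$ on which $|\re H|\leq\varepsilon\omega$ is at most $C\varepsilon^{c/\log M}$, where $c,C$ depend only on~$d$.
\end{lemma}
\begin{proof}
By the Borel--Carath\'eodory inequality, $|\re H(s_0)|\geq c\omega$ for some $s_0\in B(t,2\rho)$. The restriction of $\re H$ to a real line through $s_0$ extends holomorphically to a disk of radius $18\rho$, with bound $M\omega$. Apply Cartan's minimum modulus estimate~\cite[Lecture~11]{Levin} on each such line and integrate in polar coordinates.
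\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{proof1}
\subsection{Continuation to the shift locus}
\begin{lemma}\label{cont}
Let $f\in\mathcal H_d$ and let $X\subset J(f)$ be a compact forward invariant set containing only finitely many cycles. Then $X$ continues along some path from $f$ to the shift locus.
\end{lemma}
\begin{proof}
By induction, it suffices to reach a hyperbolic polynomial with fewer attracting cycles in~$\C$. Fix such a cycle, and consider the finitely many components of its basin which meet a critical orbit. In suitable Riemann coordinates, $f$ acts between them by Blaschke products fixing~$0$. These can be deformed arbitrarily, with fixed degrees, along a path in $\mathcal H_d$: insert the new products on large disks, interpolate quasiconformally and straighten (see~\cite[Section~4.2]{BF}).

We deform them so that each has at most one critical point, different from~$0$. Starting with one critical point $a$ in the immediate basin, we place the other critical points of the immediate basin on its orbit. Working backwards through the remaining components, we place their critical values in the grand orbit of~$a$. Now the cycle has non-zero multiplier, and all critical points in its basin lie in one grand orbit. Call them \emph{related}.

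Apply Lemma~\ref{pinch} with $q$ larger than all periods occurring in~$X$, and denote the limits by $f_\infty$ and $\eta_\infty$. The cycle becomes a parabolic cycle $Z$. The unrelated critical points remain in attracting basins, so the related ones lie in the basin of~$Z$.

For large $\tau$ the map $f_\tau$ is injective on a fixed neighborhood of $Z$. Hence $f$ is injective on the compact invariant set $E=J(f)\cap\eta_\infty^{-1}(Z)$. Since $f$ is expanding there, $E$ is a finite union of cycles. Their images under $\eta_\tau$ merge with a cycle whose multiplier tends to $e^{2\pi i/q}$, so their periods are divisible by~$q$. Thus $E\cap X=\emptyset$. It follows that $\eta_\infty(X)$ is a compact invariant subset of $J(f_\infty)$ disjoint from the closure of the critical orbits, and hence a hyperbolic set. By uniqueness, its continuation to $f_\tau$ is given by $\eta_\tau$ for large~$\tau$. So $X$ continues to a neighborhood of $f_\infty$.

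The relations between the related critical points define an algebraic variety of critically marked polynomials which contains all $f_\tau$. Choose in it a holomorphic disk through $f_\infty$ on which the multiplier of $Z$ is not constant. Then some critical orbit is not a normal family at $f_\infty$; see~\cite[Theorem~4.2]{McM}. This must be the orbit of the related points. By Montel's theorem they escape for parameters arbitrarily close to $f_\infty$. These parameters are hyperbolic and have one attracting cycle fewer.
\end{proof}

It suffices to prove Theorem~\ref{thm1} in a ball $\Omega$ with closure in $\mathcal H_d$. We write $f_s$ for the polynomial with parameter $s\in\Omega$ and put $\beta(s)=\beta(f_s)$. We identify the Julia sets by their holomorphic motion. Then the functions $\chi_\nu(s)$ are pluriharmonic and uniformly bounded near $\overline\Omega$, and $\beta$ is Lipschitz.

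\begin{lemma}\label{cycles}
For almost every $t\in\Omega$, no cycle in $J(f_t)$ has a real multiplier, and different cycles in $J(f_t)$ have different Lyapunov exponents.
\end{lemma}
\begin{proof}
Continue two cycles, with periods $q,q'$ and multipliers $\lambda,\lambda'$, to the polynomials $z^d+c$ with $c$ large. All multipliers tend to $\infty$ with $c$. So $\lambda$ is not constant, which gives the first claim. If the exponents agree on a set of positive measure, then $\lambda^{q'}/\lambda'^{\,q}$ is constant. The algebraic function $\lambda(c)$ has a zero over some finite~$c$. There both cycles contain $0$ and hence coincide. As a superattracting cycle has a unique continuation, they coincide identically.
\end{proof}

Let $X_t$ be the union of all bi-infinite orbits of $f_t$ on which the function $\Delta$ of Lemma~\ref{mane} vanishes. This set is compact, and an invariant measure is maximizing if and only if it is supported on $X_t$. For almost every $t$ it contains at most one cycle, so that Lemma~\ref{cont} applies to it.

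\begin{lemma}\label{grad}
For almost every $t\in\Omega$, the function $\beta$ is differentiable at $t$ and $\nabla\beta(t)\neq0$.
\end{lemma}
\begin{proof}
Differentiability follows from Rademacher's theorem. Suppose that $t$ is as in Lemma~\ref{cycles} and $\nabla\beta(t)=0$. Let $\nu$ be maximizing at~$t$. Continuation to $z^d+c$ shows that $\chi_\nu$ is not constant. Hence
\[
\beta(t+v)\geq\chi_\nu(t+v)=\beta(t)+\re P_t(v)+O(|v|^{r+1}),
\]
where $P_t\neq0$ is a homogeneous polynomial of some degree $r\geq2$.

If these $t$ do not form a null set, we can fix $r$ and find, for each $\varepsilon>0$, a polynomial $P\neq0$ with $\|P_t-P\|\leq\varepsilon\|P\|$ on a set of positive outer measure. If $t$ is a density point of this set, it contains points within $o(|v|)$ of $t$, $t+v$ and $t+2v$. Adding the above inequalities around this triangle gives
\[
(2+(-2)^r)\re P(v)\leq(C_r\varepsilon\|P\|+o(1))|v|^r.
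\]
For small $\varepsilon$ this fails in a suitable direction~$v$.
\end{proof}

\subsection{A Diophantine condition}
By Lemma~\ref{entropy} and the variational principle, $X_t$ has zero topological entropy unless $f_t(z)=z^d$. As $f_t$ is expanding, $X_t$ then has box dimension zero and is totally disconnected.

Let $\Sigma$ be a two-sided one-step subshift of finite type. We write its points as $ab$, with \emph{past} $a=\dots a_{-2}a_{-1}$ and \emph{future} $b=b_0b_1\dots$. A \emph{coding} consists of such a $\Sigma$ and a continuous injection $b\mapsto z_s(b)\in J(f_s)$ which conjugates the shift to $f_s$ and follows the holomorphic motion. We require the images of the cylinders of length one to be so small that the inverse branches below are defined on much larger disks.

Every totally disconnected $X_t$ is covered by a coding. Indeed, a fine clopen partition conjugates $X_t$ to a subshift, and shadowing extends the conjugacy to a finite type approximation of high order. By expansivity there are only countably many codings.

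Given a coding, let $\phi_s(b)$ be a continuous branch of $\log f_s'(z_s(b))$. Let $\varphi_{a,n}$ be the branch of $f_s^{-n}$ taking $z_s(b)$ to $z_s(a_{-n}\dots a_{-1}b)$. As in~\cite{GS,BHLS} we put
\begin{equation}\label{xi}
\xi_a(z)=\sum_{n=1}^\infty\frac{d}{dz}\log f_s'(\varphi_{a,n}(z)).
\end{equation}
All these quantities are holomorphic in $s$. They change by an exponentially small amount, uniformly in $\Omega$, when distant letters are changed. We shall consider the functions of $s$ given by
\begin{gather}
T=\xi_a(z_s(b))-\xi_{a'}(z_s(b)),\label{T}\\
H=\sum_{i=1}^g\int_{z_s(b_i)}^{z_s(b_{i+1})}\xi_{a_i}(z)\,dz.\label{H}
\end{gather}
In~\eqref{H} the $a_i$ are pasts, the $b_i$ are futures with a common first letter, and indices are taken modulo~$g$.

Fix for every finite word an extension to a past and an extension to a future. A \emph{test function} is one of the following:
\begin{itemize}
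\item a function \eqref{T} or \eqref{H} formed with such extensions;
\item $i\lambda$, where $\lambda$ is the multiplier of a periodic sequence $v^\infty$;
\item the difference of the means of $\phi_s$ over two periodic sequences $v^\infty$ and $v'^{\,\infty}$.
\end{itemize}
A test function is thus specified by a list of words $x_i$. We say that it has \emph{order} $N$ if all $|x_i|\leq N$. Its \emph{weight} is then $\log N\cdot\sum\Lambda(x_i)$.

\begin{lemma}\label{dioph}
There is $C_0$ such that the following holds for almost every $t\in\Omega$, every coding and all sufficiently large $N$. Let $H$ be a test function of order $N$ and weight at most $\kappa$. Suppose that~\eqref{doub} holds, with $B(t,20\rho)\subset\Omega$, $1/\rho\in\{1,\dots,N\}$ and $2\leq M\leq e^N$. Then
\[
|\re H(t)|\geq M^{-C_0\kappa}\omega.
\]
\end{lemma}
\begin{proof}
We may restrict $M$ to powers of $2$. Fix $H$, $\rho$ and $M$, and put $m=\sum\Lambda(x_i)$. Cover the bad parameters, with bounded overlap, by balls of radius $\rho$ centered at bad parameters. In such a ball the value of $\omega$ is at most $2M$ times its value at the center. By Lemma~\ref{remez}, the bad set therefore has measure at most $CN^{-cC_0m}$.

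Each piece of a word is described by a letter, or by a position and a length. So there are at most $N^{Cm}$ choices of $H$, $\rho$ and $M$. For large $C_0$ the sum over $m$ and $N$ converges, and the Borel--Cantelli lemma applies.
\end{proof}

From now on we fix $t$ as in Lemmas~\ref{cycles}--\ref{dioph}, with $f=f_t$ different from $z^d$. We also fix a coding which covers $X_t$, and let $K\subset\Sigma$ be the corresponding subshift. Our aim is to show that $K$ is a single cycle. Constants may depend on these choices, and $p$ and $\kappa$ refer to~$K$. We put $\theta=e^{-\beta(t)}$ and $z_b=z_t(b)$.

\begin{lemma}\label{tang}
If $ab,a'b\in K$ and $a_{-1}\neq a'_{-1}$, then the function~\eqref{T} satisfies $T(t)\neq0$.
\end{lemma}
\begin{proof}
Continue $X_t$ to $z^d+c$. Let $y_0$ be the point corresponding to $b$, and $y_1\neq y_1'$ its preimages given by $a$ and $a'$. At $y_0$ the series~\eqref{xi} begins with
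\[
\frac{d-1}{d(y_0-c)}+\frac{(d-1)y_1}{d^2(y_0-c)(y_1-c)},
\]
and the remaining terms are of smaller order as $c\to\infty$. Thus $T\sim(d-1)(y_1-y_1')/(dc)^2$, and $T$ is not constant.

Keeping only $N$ letters of $a,a',b$, we obtain test functions $T_N$ of weight $o(N)$ which converge exponentially fast to $T$. They satisfy~\eqref{doub} with fixed $\rho$ and $M$. Lemma~\ref{dioph} gives $|T_N(t)|\geq e^{-o(N)}$, and so $T(t)\neq0$.
\end{proof}

\subsection{Rectangles and polygons}
Every invariant measure $\nu$ on $X_t$ satisfies $\nabla\chi_\nu(t)=\nabla\beta(t)$. Hence the Birkhoff averages of the gradient of $\re\phi_s$ at $s=t$ converge to $\nabla\beta(t)$, uniformly on~$K$. As $\Delta=0$ on $X_t$, we find for futures $b$ of $K$ and $s$ near $t$ that
\begin{equation}\label{der}
\begin{aligned}
|(f_s^n)'(z_s(b))|&=\theta^{-n}e^{O(1+n|s-t|)},\\
|(f_s^n)'(z_s(b))|&\geq c\,\theta^{-n}e^{cn|s-t|}\quad\text{if }s-t\in\R_+\nabla\beta(t).
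\end{aligned}
\end{equation}

Let $w$ be a word. A past $a$ lies \emph{over} $w$ if $aw$ occurs in $K$. A future lies \emph{over} $w$ if it occurs in $K$ and begins with~$w$. For pasts $a\neq a'$ and futures $b\neq b'$ over $w$ we call
\[
W=W(a,a';b,b')=\int_{z_s(b')}^{z_s(b)}(\xi_a-\xi_{a'})\,dz
\]
a \emph{rectangle}. Its \emph{level} is $i+j$, where $i$ is the length of the common suffix of $a,a'$ and $j$ is that of the common prefix of $b,b'$. By bounded distortion, $|W(s)|$ is at most a constant times the contraction of the inverse branch of $f_s^{i+j}$ along these common letters.

Let $\zeta_a$ be the value of $\xi_a$, for $s=t$, at a fixed point of the cylinder of $w$. If $w$ is long enough, then
\begin{equation}\label{bil}
\begin{gathered}
|\zeta_a-\zeta_{a'}|\asymp\theta^i,\qquad|z_b-z_{b'}|\asymp\theta^j,\\
W(t)=(\zeta_a-\zeta_{a'})(z_b-z_{b'})\bigl(1+O(\theta^{|w|})\bigr).
\end{gathered}
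\end{equation}
Indeed, $\xi_a-\xi_{a'}=((\xi_{\tilde a}-\xi_{\tilde a'})\circ\varphi_{a,i})\varphi_{a,i}'$, where $\tilde a,\tilde a'$ are obtained by deleting the common suffix. The first factor is bounded away from $0$ near the cylinder, by Lemma~\ref{tang} and compactness.

If $ab,a'b'\in K$ and $b_0=b_0'$, then at $s=t$ we have
\begin{equation}\label{mono}
0\leq u(z_{b'})-u(z_b)-\re\int_{z_b}^{z_{b'}}\xi_a\,dz\leq\re W(a,a';b,b').
\end{equation}
This is the argument of~\cite[Lemma~4.3]{BHLS}: the middle term equals $\sum_{n\geq1}\Delta(\varphi_{a,n}(z_{b'}))$, and adding the same term with the two points interchanged gives $\re W$.

\begin{lemma}\label{sum}
There is $C_1$ such that the following holds for large $N$. Let $H$ be given by~\eqref{H}, with pasts and futures over $w$. Suppose that $H$ is a sum of at most $M$ rectangles over $w$, where $M\geq2$, that their least level is $\ell\leq N$, and that $|H(t)|\geq\theta^\ell/M$. If $|w|\geq C_1\log M$ and $C_1g\kappa(N)\log M\leq N$, then
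\[
|\re H(t)|\geq M^{-C_1g\kappa(N)}\theta^\ell.
\]
\end{lemma}
\begin{proof}
Let $\rho$ be the reciprocal of an integer, comparable to $A(\log M)/\ell$, where $A$ is a large constant. Since $\ell\geq|w|$, the number $\rho$ is small if $C_1$ is large compared to~$A$. By~\eqref{der} we have $|H|\leq M^C\theta^\ell$ on $B(t,20\rho)$, while
\[
|H(s)|\leq CM\theta^\ell e^{-c\ell\rho}\leq\frac{\theta^\ell}{2M}
\]
for some $s\in B(t,\rho)$. Thus $\omega\geq\theta^\ell/(2M)$, and~\eqref{doub} holds with $M$ replaced by $M^C$.

Keep only $LN$ letters of each past and future, with a constant $L$ so large that $H$ changes by at most $\theta^Ne^{-2N}$ in $\Omega$. The result is a test function of order $LN$ and weight $O(g\kappa(N))$. The claim follows from Lemma~\ref{dioph}.
\end{proof}

A single rectangle has the form~\eqref{H} with $g=2$. Apply Lemma~\ref{sum} with $M$ constant, and use~\eqref{mono} for the sign. This gives $\re W(t)\geq2\delta|W(t)|$, where $\delta=e^{-C\kappa(N)}$, provided $ab,a'b'\in K$, the level is at most $N$, and $N$ and $|w|$ are large. Consequently, if $|w|\geq h\geq C_2\kappa(N)$ with a large constant $C_2$, then
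\begin{equation}\label{cone}
(\zeta_a-\zeta_{a'})(z_b-z_{b'})\bigl(1+O(\theta^h)\bigr)\in S:=\{z\colon\re z\geq\delta|z|\}.
\end{equation}

An \emph{$(N,h)$-graph} is a finite bipartite graph whose vertices are pasts and futures over a word $w$ with $|w|\geq h$, such that for some $k\geq0$ and $k'\geq|w|$ with $k+k'\leq N$ the following hold:
\begin{itemize}
\item distinct pasts differ within their last $k$ letters, and distinct futures within their first $k'$ letters;
\item for each edge $(a,b)$, some point of $K$ agrees with $ab$ at the positions in $[-k-h,k'+h)$.
\end{itemize}

\begin{lemma}\label{poly}
There is $C_3$ such that, for large $N$ and $h\geq C_2\kappa(N)$, every $(N,h)$-graph is planar and has girth at least
$\max\{6,h/(C_3\kappa(N)^2)\}$.
\end{lemma}
\begin{proof}
By~\eqref{bil} and~\eqref{cone}, any two edges satisfy $(\zeta_a-\zeta_{a'})(z_b-z_{b'})\in S$. Let $D_a$ be the convex hull of the points $z_b$ with $b$ adjacent to $a$. Taking convex combinations gives
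\begin{equation}\label{hull}
(\zeta_a-\zeta_{a'})(z-z')\in S\quad\text{for }z\in D_a,\ z'\in D_{a'}.
\end{equation}
The cone $S$ contains no line. So for $a\neq a'$ this product vanishes only if $z=z'=z_b$ for a common neighbor $b$. For the same reason there is at most one common neighbor, and it gives an extreme point of both hulls. Now repeatedly remove vertices of degree at most one, and join the barycenter of each remaining $D_a$ to its extreme points. This is a planar drawing. The graph is therefore planar, and it has no cycle of length~$4$.

Suppose that $b_1,a_1,\dots,b_g,a_g$ is a cycle with $2gC_3\kappa(N)^2<h$. Changing distant letters, we may assume that $a_ib_i\in K$. Let $H$ be given by~\eqref{H}. We bound $|H(t)|$ from below and $|\re H(t)|$ from above.

By the first part, the segments $[z_{b_i},z_{b_{i+1}}]$ form a simple closed polygon. Let $\zeta=\zeta_{a_i}$ on the $i$-th side, and put $H_0=\oint\zeta\,dz$. Multiply all $z$ by a number of modulus one and all $\zeta$ by its inverse. This preserves $H_0$ and~\eqref{hull}. We choose this number so that every difference $v$ of two $z_{b_i}$, or of two $\zeta_{a_i}$, satisfies $|\im v|\geq cg^{-2}|v|$.

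List the futures as $b^1,\dots,b^g$ by increasing $\im z_b$, and the pasts as $a^1,\dots,a^g$ by increasing $\im\zeta_a$. The formal sum $\gamma=\sum_ia_i\otimes(b_{i+1}-b_i)$ has zero row and column sums. Hence
\begin{equation}\label{dec}
\gamma=\sum_{r,j<g}n_{rj}\,(a^{r+1}-a^r)\otimes(b^{j+1}-b^j).
\end{equation}
Here $n_{rj}$ is the signed number of sides with label among $a^{r+1},\dots,a^g$ which cross a horizontal line between $z_{b^j}$ and $z_{b^{j+1}}$. So $H$ is a sum of at most $g^3$ rectangles. Let $\ell$ be their least level.

With $z=x+iy$ we have $\im H_0=\oint\re\zeta\,dy+\oint\im\zeta\,dx$. Evaluate the first integral by pairing the endpoints of the horizontal chords of the polygon, and the second by pairing those of the vertical chords. By~\eqref{hull}, all contributions have the same sign, and
\[
|H_0|\geq\delta\int\sum|\zeta_{\rm right}-\zeta_{\rm left}|\,dy,
\]
where the sum runs over the horizontal chords at height~$y$. If $n_{rj}\neq0$, then at every height between $z_{b^j}$ and $z_{b^{j+1}}$ some chord has exactly one label among $a^{r+1},\dots,a^g$. Thus $|H_0|\geq c\delta g^{-4}\theta^\ell$. By~\eqref{bil} and~\eqref{dec} we have $H(t)-H_0=O(g^3\theta^{\ell+h})$. Hence Lemma~\ref{sum} applies with $M=Cg^4/\delta$, if $C_3$ is large, and gives
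\begin{equation}\label{low}
|\re H(t)|\geq e^{-Cg\kappa(N)^2}\theta^\ell.
\end{equation}

For the upper bound, let $a'b'\in K$ be the point associated with the edge $(a_i,b_{i+1})$. Compare it with $a_ib_i$ and with $a_{i+1}b_{i+1}$, using~\eqref{mono} and~\eqref{bil}. This yields
\begin{multline*}
\left|u(z_{b_{i+1}})-u(z_{b_i})-\re\int_{z_{b_i}}^{z_{b_{i+1}}}\xi_{a_i}\,dz\right|\\
\leq C\theta^{k+h}|z_{b_{i+1}}-z_{b_i}|+C\theta^{k'+h}|\zeta_{a_{i+1}}-\zeta_{a_i}|.
\end{multline*}
Taking the row of $a_i$ in~\eqref{dec} shows that $z_{b_{i+1}}-z_{b_i}=O(g^3\theta^{\ell-k})$. Taking the column of $b_{i+1}$ shows that $\zeta_{a_{i+1}}-\zeta_{a_i}=O(g^3\theta^{\ell-k'})$. Summing over $i$, we obtain $|\re H(t)|\leq Cg^4\theta^{\ell+h}$. This contradicts~\eqref{low} if $C_3$ is large.
\end{proof}

\subsection{Complexity}
\begin{lemma}\label{linear}
We have $p(n)=O(n)$, and hence $\kappa(N)=O(\log^2N)$.
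\end{lemma}
\begin{proof}
Let $m$ be large and $N=3m$. For each word of length $2m$ choose a point of $K$ which shows it on $[-m,m)$.

We first prove a polynomial bound. Put $h=\lceil C_2\kappa(N)\rceil=o(m)$. Call two chosen points left neighbors if they agree on $[-m-h,h)$, and right neighbors if they agree on $[0,m+h)$. Let $a'b'$ be a left neighbor and $a''b''$ a right neighbor of $ab$. Applying~\eqref{cone} to these two neighbors gives
\[
\re\bigl((\zeta_a-\zeta_{a''})(z_{b'}-z_b)\bigr)>0.
\]
So for each $ab$, either all the differences $z_{b'}-z_b$ or all the differences $\zeta_{a''}-\zeta_a$ lie in a sector of opening less than $\pi/2$. In a finite planar set, at most three points see all the others within such a sector, since the exterior angles of the convex hull add up to $2\pi$. Therefore $p(2m)\leq6p(m+2h)$, and $p$ grows at most polynomially.

Now put $L=\lceil\log^4m\rceil$, and let $h\geq C_2\kappa(N)$ satisfy $Lh=o(m)$. For a chosen point, let $n_r^-$ and $n_r^+$ count the chosen points which agree with it on $[-m-rh,h)$ and on $[0,m+rh)$, respectively. Call the point $r$-good if $n_{r+1}^\pm>n_r^\pm/2$ for both signs. Each point fails to be $r$-good for only $O(\log m)$ values of~$r$. So for some $r<L$, all but a proportion $O(\log^{-3}m)$ of the points are $r$-good.

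Put $k=k'=m+rh$. Two $r$-good points which agree on $[-k,h)$ also agree on $[-k-h,h)$, and likewise on the right. Thus the $r$-good points with a given word on $[0,h)$ are the edges of an $(N,h)$-graph. These graphs have at most $2p(m+Lh)$ vertices in total. If $G$ denotes the girth bound of Lemma~\ref{poly}, Euler's formula gives
\begin{equation}\label{rec}
p(2m)\leq\bigl(1+O(\log^{-3}m)\bigr)\frac{2G}{G-2}\,p(m+Lh).
\end{equation}

By the polynomial bound and Lemma~\ref{lz}, we may take $h=\lceil C_2\kappa(N)\rceil$. As $G\geq6$ and $3<2^{8/5}$, we get $p(n)=O(n^{8/5})$ and so $\kappa(N)=O(N^{3/8}\log^2N)$. We may now take $h=\lceil m^{9/10}\rceil$, for which $G\geq m^{1/10}$. Then~\eqref{rec} becomes
\[
\frac{p(2m)}{2m}\leq\bigl(1+O(\log^{-3}m)\bigr)\frac{p(m+Lh)}{m+Lh}.
\]
When this is iterated, the product of the error factors stays bounded.
\end{proof}

\begin{lemma}\label{power}
Let $j$ be large. Suppose that $av^j$ and $v^jb$ occur in $K$, where the past $a$ does not end with $v$ and the future $b$ does not begin with $v$. Then $\lambda=(f^{|v|})'(z_{v^\infty})$ satisfies $|\im\lambda|\leq C|\lambda|/j$.
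\end{lemma}
\begin{proof}
There is a point of $K$ with past $a$ and future $v^jb'$. For $j/3\leq i\leq2j/3$ there are points with past $a'v^{j-i}$ and future $v^ib$. By~\eqref{mono}, the numbers $W_i=W(a,a'v^{j-i};v^jb',v^ib)(t)$ have non-negative real part.

Apply~\eqref{bil} with $w=v^{\lfloor j/3\rfloor}$. Up to a relative error $O(\theta^{|v|j/4})$, the first factor is independent of $i$ and the second equals $z_{v^\infty}-z_{v^ib}$. By Koebe's theorem, $W_i/W_{i+1}=\lambda(1+O(\theta^{|v|j/4}))$. So many consecutive terms can lie in a half-plane only if $\arg\lambda$ is within $C/j$ of $\pi\Z$.
\end{proof}

\subsection{Finite generation}
Suppose, for a contradiction, that $K$ has an infinite minimal subset $K_0$. Let $G_n$ be its Rauzy graphs, and let $\nu$ be an invariant probability measure on it. Then $\nu$ has full support and no atoms.

\begin{lemma}\label{noper}
For large $n$, no word of $K_0$ of length at least $n/2$ has a period $q\leq\log^6n$.
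\end{lemma}
\begin{proof}
Suppose otherwise. As $K_0$ contains no cycle, $q$ tends to $\infty$ with $n$, and Lemma~\ref{power} applies with $|v|=q$ and $j\geq n/(3q)$. By~\eqref{der}, the test function $i\lambda$ satisfies~\eqref{doub} with $\rho\asymp1/q$, bounded $M$ and $\omega\geq|\lambda(t)|$. Lemma~\ref{dioph} now gives $e^{-C\log^2q}\leq Cq/n$, which is false.
\end{proof}

The next argument is modeled on the study of subshifts with acyclic extension graphs in~\cite{Tree}.

\begin{lemma}\label{fg}
The group of continuous functions $K_0\to\Z$, modulo the coboundaries $F\circ\sigma-F$ of such functions, is finitely generated.
\end{lemma}
\begin{proof}
It suffices to show that, for large $n$, every function $\psi$ of $n+1$ consecutive letters is cohomologous to a function of $n$ letters.

The branch vertices cut $G_n$ into directed arcs. By Lemmas~\ref{cass} and~\ref{linear}, their number is at most a constant $A$. Put $h=\lceil\log^5n\rceil$. There is $k\in[h,Ch]$ such that every arc is either \emph{short}, of length at most $k/A$, or \emph{long}, of length at least $100k$. A \emph{junction} is a connected component of the graph formed by the branch vertices and the short arcs.

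Given a junction, delete $k$ letters from both ends of one of its vertices to obtain a word $w$. Every vertex and edge of the junction contains $w$, and by Lemma~\ref{noper} contains it only once. Thus a long arc $\alpha$ entering the junction determines at least $100k$ letters before $w$, and a long arc $\alpha'$ leaving it determines at least $100k$ letters after~$w$. In particular, a passage from $\alpha$ to $\alpha'$ is determined by these two arcs.

The word of length $n+1$ ending with $w$ is an edge of $\alpha$. So different entering arcs differ within $2k+1$ letters of $w$, and the same holds for leaving arcs. Hence the passages $(\alpha,\alpha')$ occurring in $K_0$ are the edges of a $(2n,h)$-graph with at most $2A$ vertices. Its girth is at least $c\log n$ by Lemma~\ref{poly}, so it is a forest.

Mark an interior vertex on each long arc. The sum of $\psi$ between consecutive visits to marked vertices depends only on the passage $(\alpha,\alpha')$. On a bipartite forest, every integer function of the edges has the form $\psi_1(\alpha)+\psi_2(\alpha')$ with integer $\psi_1,\psi_2$. So $\psi$ is cohomologous to the function which equals $\psi_1(\alpha)+\psi_2(\alpha)$ at the marked vertex of $\alpha$ and vanishes at unmarked vertices.
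\end{proof}

Call a continuous function $\psi\colon K_0\to\Z$ \emph{flat} if $\psi=r+F\circ\sigma-F$, with $r\in\Q$ and a locally constant $F\colon K_0\to\Q$. The flat functions form a subgroup, and $r=\int\psi\,d\nu$. By Lemma~\ref{fg} there is a positive integer $Q$ such that
\begin{equation}\label{Q}
Q\int\psi\,d\nu\in\Z\quad\text{for every flat }\psi.
\end{equation}

\subsection{Monodromy}
We now construct flat functions violating~\eqref{Q}.

\begin{lemma}\label{flat}
Continue $K_0$ along a path starting at $t$, and let $\phi^1,\phi^2$ be the analytic continuations of $\phi_s|_{K_0}$ to two points of this path. If $\phi^1-\phi^2-\pi i\psi$ is constant and $\psi$ is integer-valued, then $\psi$ is flat.
\end{lemma}
\begin{proof}
Two simple directed cycles of $G_n$ spell periodic sequences $v^\infty$ and $v'^{\,\infty}$ with $|v|,|v'|\leq Cn$. Each of $v,v'$ is a concatenation of boundedly many words of $K$. So the difference $H$ of the means of $\phi_s$ is a test function of order $O(n)$ and weight $O(\log^2n)$.

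As $\Delta$ is Lipschitz and vanishes on $X_t$, we have $\re H(t)=O(\theta^n)$. Also $H$ is bounded in $\Omega$, uniformly in~$n$. Apply Lemma~\ref{dioph} with fixed $\rho$ and $M=C/\omega$, unless $\omega$ is already exponentially small. It follows that
\begin{equation}\label{small}
|H(s)-H(t)|\leq C\exp(-cn/\log^2n)
\end{equation}
on a fixed ball around $t$.

Replace each point of the two periodic orbits by a future of $K_0$ with the same first $n$ letters. This preserves~\eqref{small}, and $H$ now continues, with a uniform bound, through a fixed chain of balls along the path. By the three circles theorem, \eqref{small} holds along the whole path, with other constants.

Hence the means of $\psi$ over the two cycles differ by $o(n^{-2})$. They are rational numbers with denominators $O(n)$, so they are equal for large~$n$. Thus all directed cycles of the strongly connected graph $G_n$ have the same mean $r$, and $\psi-r$ is the coboundary of a rational-valued function of the vertices.
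\end{proof}

By Lemmas~\ref{cont} and~\ref{shift} we can continue $K_0$ to any point of the shift locus, and regard it there as a subshift on $d$ symbols.

\medskip
\emph{The case $d\geq3$.} Consider $\prod_k(z-R\alpha_k)$, with distinct $\alpha_k$ of sum zero and $R$ large. The symbol $k$ corresponds to the part of the Julia set near $R\alpha_k$, where the derivative is asymptotic to $R^{d-1}\prod_{l\neq k}(\alpha_k-\alpha_l)$. A full twist of $\alpha_j$ and $\alpha_k$ around each other therefore adds $2\pi i(1_{[j]}+1_{[k]})$ to $\phi$. Here $1_{[k]}(x)$ indicates that $x_0=k$. We may precede this twist by any loop in the shift locus. Since $d\geq3$, Lemmas~\ref{shift} and~\ref{flat} show that $1_{[k]}\circ\Theta$ is flat on $K_0$, for every $k$ and every automorphism $\Theta$ of the one-sided $d$-shift.

In particular, each $1_{[k]}$ is flat. Summing its coboundary equation over a long interval, we find $m$ such that every letter of a point of $K_0$ is determined by the $m$ letters on each side of it.

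Choose $j\neq k$ such that the sequences $y_n=1_{\{j,k\}}(x_n)$, for $x\in K_0$, are not periodic. This is possible since these indicators, taken over all pairs, determine $x$. Fix a long word of $y$ beginning with $1$, and call the starting positions of its occurrences \emph{sites}. If the word is long enough, then sites in points of $K_0$ are more than $\max\{m,Q\}$ apart. The set $E$ of points with a site at $0$ satisfies $0<\nu(E)<1/Q$.

Let $x^*$ be obtained from $x$ by replacing the letters at all sites by $*$. For $x\in E$, the sequence $x_1^*x_2^*\dots$ determines $x_1x_2\dots$, by the choice of $m$. As $\nu$ has zero entropy, it therefore determines $x_0$ almost surely. Hence there is a word $V$ such that the function
\[
\psi(x)=\bigl(1_{[j]}(x)-1_{[k]}(x)\bigr)\,1_E(x)\,1_{\{x_1^*\dots x_{|V|}^*=V\}}
\]
has non-zero integral.

On the full shift, let $\Theta$ interchange $j$ and $k$ at every site which is followed by $V$ in $x^*$. This preserves $y$ and $x^*$, so $\Theta$ is an involutive automorphism. Thus $\psi=1_{[j]}-1_{[j]}\circ\Theta$ is flat. But $0<|\int\psi\,d\nu|<1/Q$, contradicting~\eqref{Q}.

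\medskip
\emph{The case $d=2$.} Here we use a path which crosses the Mandelbrot set; such paths were studied by Atela~\cite{Atela}. Identify the futures of $K_0$ with the angles having them as binary expansions. These angles form a compact set $A\subset(0,1)$ of irrational numbers. Put $\alpha_0=\min A$ and $\alpha_j=2^j\alpha_0\bmod1$. For parameter angles $0<\tau<\alpha_0$, Lemma~\ref{rays} shows that the ray of angle $\alpha\in A$ lands at the corresponding point $z_c(\alpha)$.

By recurrence, there are arbitrarily large $n$ with $\alpha_n<\alpha_j$ for $0<j<n$. Put
\[
k=\lfloor2^n\alpha_0\rfloor,\qquad\tau_-=\frac{k}{2^n-1},\qquad\tau_+=\frac{k+1}{2^n-1},\qquad I=[\tau_-,\tau_+].
\]
Then $\alpha_0-\tau_-=(\alpha_n-\alpha_0)/(2^n-1)$. Hence $\alpha_0$ is interior to $I$. Moreover, for $0<j<n$ the fractional part of $2^j\tau_-$ exceeds $\alpha_0$, and so is at least $\tau_+$. Since $2^j\tau_+=(k+1+\tau_+)/2^{n-j}$, an integer translate of $2^jI$ lies in $[\tau_+,1+\tau_+/2]$. Thus $2^jI$ misses the interior of $I$ modulo~$1$.

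Let $\tau$ be interior to $I$. Then $I,\dots,2^{n-2}I$ contain neither $\tau/2$ nor $(\tau+1)/2$, while $2^{n-1}I$ contains both. So $\tau_-$ and $\tau_+$ have the same itinerary, and their dynamic rays land together. No two angles of period $n$ are closer than these. By Lemma~\ref{rays}, the parameter rays $\tau_\pm$ land at a common parabolic parameter $c_*$.

The Julia set for $c_*$ is locally connected. The rays with angles in $A$ land on a compact invariant set without periodic points, which is therefore hyperbolic. These rays and their landing points persist under perturbation. So we can continue $z_c(\alpha)$ from $c=\infty$ along the parameter ray $\tau_-$ to $c_*$, and back to $\infty$ along $\tau_+$. Lemma~\ref{flat} applies to the two ends of this path. Indeed, $\phi_c-\frac12\log c$ is holomorphic in $c^{-1/2}$ at $\infty$, and subtracting $\frac12\log c$ does not affect the function $H$ in its proof.

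Define $\arg z_c(\alpha)$ by continuation along the dynamic ray, starting with $2\pi\alpha$ at infinity. This is continuous along our path. Let $c\to\infty$ with angle $\tau$. Then $z_c(\alpha)\sim\pm\sqrt{-c}$, and the dynamic ray does not cross the rays $\tau/2$ and $(\tau+1)/2$. So $\arg z_c(\alpha)/(2\pi)$ tends to the midpoint of the component of $\R\setminus\frac12(\tau+\Z)$ containing $\alpha$. Between the two ends, the argument therefore changes by
\[
\pi(\tau_+-\tau_-)-\pi1_I(2\alpha).
\]
Thus $1_I\circ\sigma$ is flat. But $\nu(I)>0$, and $\nu(I)\to0$ as $n\to\infty$. This again contradicts~\eqref{Q}.

\subsection{Completion of the proof}
We have shown that every minimal subset of $K$ is a cycle. By Lemma~\ref{cycles} there is only one, say $\Gamma$, given by $v^\infty$. If $K\neq\Gamma$, then a point of $K\setminus\Gamma$ accumulates on $\Gamma$ in both time directions. Hence the hypothesis of Lemma~\ref{power} holds for arbitrarily large $j$. The multiplier of $\Gamma$ is then real, contrary to Lemma~\ref{cycles}. So $K=\Gamma$.

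It remains to prove stability. Let $V$ be a small neighborhood of $\Gamma$ in $J=J(f)$. Since $X_t=\Gamma$, compactness shows that $\Delta$ exceeds a positive constant within a bounded time before or after each visit to $J\setminus V$. Hence every invariant measure $\nu$ satisfies
\[
\chi_\nu(t)-\chi_\Gamma(t)=-\int\Delta\,d\nu\leq-c\,\nu(J\setminus V).
\]
During a stay in $V$ an orbit shadows $\Gamma$. The sum of $\log|f_s'|-\chi_\Gamma(s)$ over this stay is thus a pluriharmonic function of $s$, bounded independently of the length of the stay. It therefore differs from its value at $t$ by $O(|s-t|)$. By the ergodic theorem,
\[
\chi_\nu(s)-\chi_\Gamma(s)\leq(C|s-t|-c)\,\nu(J\setminus V).
\]
For $s$ near $t$ the right side is negative unless $\nu$ is supported on $\Gamma$. So the conclusion of Theorem~\ref{thm1} holds in a neighborhood of almost every $t\in\Omega$. \qed

\section{Proof of Corollary~\ref{cor}}\label{proofcor}
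Lemma~\ref{mane} gives $|(f^n)'|\leq Ce^{n\beta(f)}=C|\lambda|^{n/q}$ on $J(f)$. By shadowing, this also holds for orbits as long as they stay in a small neighborhood of $J(f)$. Outside this neighborhood the derivatives of the iterates are uniformly bounded in the spherical metric. This proves the upper bound. The lower bound holds since $U$ contains an iterated preimage of the cycle, and $J(f)$ contains no critical point.

Let $\Phi$ be a Poincar\'e function of a point with period $q'$ and multiplier $\lambda'$. Then
\[
|\lambda'|^n\Phi^\#(\lambda'^{\,n}w)=(f^{nq'})^\#(\Phi(w))\,|\Phi'(w)|.
\]
For a small disk $D$ around $0$, the supremum of $\Phi^\#$ over $\lambda'^{\,n}D$ is therefore comparable to $(e^{q'\beta(f)}/|\lambda'|)^n$. This is bounded if and only if the point has Lyapunov exponent $\beta(f)$. \qed

\section{Proof of Theorem~\ref{thm2}}\label{proof2}
For small $\varepsilon>0$ and $-\varepsilon\leq\tau\leq\varepsilon$ put
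\[
Q(z)=z(z^2-\varepsilon)\bigl((z^2-2)^2-\varepsilon\bigr),\qquad P_\tau(z)=(z^2-1)Q(z+\tau).
\]
The nine zeros of $P_\tau$ are simple. As $\varepsilon\to0$ we have $P_\tau'(\pm1)\to2$ and $P_\tau''(\pm1)\to\mp2$, while $P_\tau'\to0$ at the other zeros. Moreover, $P_\tau'(1)-P_\tau'(-1)=2Q(1+\tau)-2Q(1-\tau)$ has the sign of $-\tau$.

Fix a small $\varepsilon$ and let $f_\tau=RP_\tau$ with $R$ large. Then all critical points escape. On the disk $|z|<3$ there are nine inverse branches, one for each zero, with derivatives $O(1/R)$. Changing one letter in the itinerary of a cycle changes the logarithm of the modulus of its multiplier by the corresponding difference of $\log|P_\tau'|$, up to $O(1/R)$. Hence a maximizing cycle uses only the branches at $\pm1$, and so is real. Also, for $\tau=\pm\varepsilon$ the fixed point $\mp1$ is maximizing.

We claim that there is at most one maximizing cycle for each $\tau$. Let $F$ be a finite union of such cycles, and let $F_\pm$ be its part near $\pm1$. If a past $a$ in $F$ ends in $F_-$ and a past $a'$ in $F$ ends in $F_+$, then~\eqref{xi} gives
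\[
\xi_a-\xi_{a'}=\frac1R\left(\frac{P_\tau''(-1)}{P_\tau'(-1)^2}-\frac{P_\tau''(1)}{P_\tau'(1)^2}\right)+O(R^{-2})>0\quad\text{on }[-2,2].
\]
The inverse branches are defined on the whole disk, so~\eqref{mono} holds without the condition $b_0=b_0'$. It shows that $f_\tau(F_+)$ lies to the left of $f_\tau(F_-)$.

The map $f_\tau$ is increasing on $F_-$ and on $F_+$. Number the points of $F$ as $0,\dots,N-1$ from left to right. Then $f_\tau$ acts by $j\mapsto j+k\bmod N$, where $k$ is the number of points in $F_+$. If $k$ and $N$ had a common factor, the points $0$ and $1$ would have the same itinerary, which is impossible. So $F$ is a single cycle.

For each periodic itinerary, the set of $\tau$ for which it is maximizing is closed. These countably many sets are pairwise disjoint, and at least two are non-empty. By Sierpi\'nski's theorem they cannot cover $[-\varepsilon,\varepsilon]$. For any remaining $\tau$ the supremum in~\eqref{prz} is not attained. \qed

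\begin{thebibliography}{99}
\bibitem{Atela} P. Atela, The Mandelbrot set and $\sigma$-automorphisms of quotients of the shift. Trans. Amer. Math. Soc. 335 (1993), 683--703.
\bibitem{BYZ} W. Bergweiler, X. Yao and J. Zheng, Lyapunov exponents and related concepts for entire functions. Math. Z. 288 (2018), 855--873.
\bibitem{Tree} V. Berth\'e, C. De Felice, F. Dolce, J. Leroy, D. Perrin, C. Reutenauer and G. Rindone, Acyclic, connected and tree sets. Monatsh. Math. 176 (2015), 521--550.
\bibitem{BHLS} F. Bianchi, J. Huang, Z. Li and Y. Sun, Lyapunov maximizing measures for hyperbolic rational maps. arXiv:2612.28935.
\bibitem{BDK} P. Blanchard, R. L. Devaney and L. Keen, The dynamics of complex polynomials and automorphisms of the shift. Invent. Math. 104 (1991), 545--580.
\bibitem{Bousch} T. Bousch, Le poisson n'a pas d'ar\^etes. Ann. Inst. H. Poincar\'e Probab. Statist. 36 (2000), 489--508.
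\bibitem{BM} T. Bousch and J. Mairesse, Asymptotic height optimization for topical IFS, Tetris heaps, and the finiteness conjecture. J. Amer. Math. Soc. 15 (2002), 77--111.
\bibitem{BF} B. Branner and N. Fagella, Quasiconformal surgery in holomorphic dynamics. Cambridge Univ. Press, 2014.
\bibitem{Cassaigne} J. Cassaigne, Special factors of sequences with linear subword complexity. In: Developments in language theory II, World Scientific, 1996, 25--34.
\bibitem{Contreras} G. Contreras, Ground states are generically a periodic orbit. Invent. Math. 205 (2016), 383--412.
\bibitem{CT} G. Cui and L. Tan, Hyperbolic-parabolic deformations of rational maps. Sci. China Math. 61 (2018), 2157--2220; arXiv:1501.01385.
\bibitem{DP} L. DeMarco and K. M. Pilgrim, Polynomial basins of infinity. Geom. Funct. Anal. 21 (2011), 920--950.
\bibitem{EL} A. E. Eremenko and G. M. Levin, Periodic points of polynomials. Ukrainian Math. J. 41 (1989), 1258--1262.
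\bibitem{GS} R. Gao and W. Shen, Low complexity of optimizing measures over an expanding circle map. arXiv:2206.05467.
\bibitem{GSZ} R. Gao, W. Shen and R. Zhang, Typicality of periodic optimization over an expanding circle map. arXiv:2501.10949.
\bibitem{HKL} Z. Hao, I. Koval and Z. Li, Prevalence of the periodicity of maximizing measures. arXiv:2611.34744.
\bibitem{HO} B. R. Hunt and E. Ott, Optimal periodic orbits of chaotic systems. Phys. Rev. Lett. 76 (1996), 2254--2257.
\bibitem{LZ} A. Lempel and J. Ziv, On the complexity of finite sequences. IEEE Trans. Inform. Theory 22 (1976), 75--81.
\bibitem{Levin} B. Ya. Levin, Lectures on entire functions. Amer. Math. Soc., 1996.
\bibitem{McM} C. T. McMullen, Complex dynamics and renormalization. Princeton Univ. Press, 1994.
\bibitem{Milnor} J. Milnor, Periodic orbits, external rays and the Mandelbrot set: an expository account. Ast\'erisque 261 (2000), 277--333.
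\bibitem{PU} F. Przytycki and M. Urba\'nski, Conformal fractals: ergodic theory methods. Cambridge Univ. Press, 2010.
\end{thebibliography}
\end{document}
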